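\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ca}{\mathbb{O}P^2}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spin}{Spin}

\title[Polar foliations, rank rigidity and the Cayley plane]{Polar foliations of compact symmetric spaces, rank rigidity and the Cayley plane}
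\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A singular Riemannian foliation is called polar if it admits sections, and hyperpolar if the sections are flat. We prove that every polar foliation on an irreducible symmetric space of compact type and higher rank is hyperpolar, except for the foliation by points. This was known in codimension at least three, through the theory of buildings, and for group actions, through case-by-case classification. Our proof settles the remaining case. It treats all codimensions at once and uses neither tool. We also classify the polar foliations of the Cayley projective plane: there are eight non-trivial ones, and exactly one of them is inhomogeneous. In particular, every isoparametric family of hypersurfaces in the Cayley plane is homogeneous.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

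Let a compact Lie group $G$ act by isometries on a compact Riemannian manifold $M$. Palais' Principle of Symmetric Criticality \cite{Pa} reduces the search for critical points of a $G$-invariant functional to the space of $G$-invariant functions. Alexandrino, Cavenaghi, Corro and Inagaki \cite{ACCI} established a version of this principle for a class of singular Riemannian foliations (SRF for short). Their main source of examples that need not come from a group action is the class of isoparametric foliations. Let us recall the relevant notions.

\begin{definition}
An SRF $\F$ on a complete Riemannian manifold is \emph{polar} if through each regular point there is a complete, totally geodesic, immersed submanifold of complementary dimension, called a \emph{section}, that meets all the leaves and always orthogonally. It is \emph{hyperpolar} if the sections are flat. It is \emph{isoparametric} if it is polar and the mean curvature field of the regular leaves is basic. It is \emph{homogeneous} if its leaves are the orbits of an isometric action.
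\end{definition}

On a simply connected symmetric space of non-negative curvature, every polar foliation is isoparametric \cite{LR}. These spaces are therefore the natural setting for the results of \cite{ACCI}, and one is led to the following question.

\begin{question}\label{question}
What are the polar foliations of a compact symmetric space? Which of them are inhomogeneous, so that Palais' original principle does not already apply to them?
\end{question}

For spheres this is the classical theory of isoparametric submanifolds, see \cite{Mu,FKM,Th}. For complex and quaternionic projective spaces one lifts the foliation to a sphere, see \cite{DV,DG}. This leaves the spaces of higher rank and the Cayley plane $\Ca$, which is not the base of a Hopf fibration.

In higher rank the central problem is whether polar implies hyperpolar. For group actions on irreducible spaces this was conjectured by Biliotti \cite{Bi}. It was proved by Kollross and Lytchak \cite{KL}, building on the classification work of \cite{Ko07}. For foliations, Lytchak \cite{Ly14} proved it in codimension at least three, using topological spherical buildings. That method meets an obstacle in codimension two, because geometries of type $C_3$ need not be covered by buildings, and the study of such geometries in \cite{KrL} assumes homogeneity. To our knowledge, the case of inhomogeneous foliations of codimension two has remained open. Our first result settles it.

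\begin{theorem}\label{thm-rank}
Let $M$ be an irreducible symmetric space of compact type and of rank at least two. Then every polar foliation on $M$, other than the foliation by points, is hyperpolar.
\end{theorem}

The proof does not use the earlier cases. So it also gives a short proof of Biliotti's conjecture that relies on no classification of actions. Combining it with the splitting theorem of \cite{Ly14} and with the known results on hyperpolar foliations \cite{Ch,Ko02}, we obtain the following.

\begin{corollary}\label{cor}
Let $\F$ be a polar foliation on a simply connected symmetric space $M$ of non-negative curvature.
\begin{enumerate}[(a)]
\item $(M,\F)$ is a direct product of a foliation by points, a hyperpolar foliation, and polar foliations of compact symmetric spaces of rank one. Some of these factors may be absent.
\item Assume that $M$ is irreducible of rank at least two, and that $\F$ has codimension at least two and is not the foliation by points. Then the leaves of $\F$ are the orbits of a Hermann action.
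\end{enumerate}
\end{corollary}

Our second result answers Question \ref{question} for the Cayley plane, whose curvature we normalize to lie in $[1,4]$. Fix $p\in\Ca$ and let $h\colon S^{15}\to S^8$ be the octonionic Hopf map of the unit sphere of $T_p\Ca$. Define functions on $S^8\subset\R^9$ by
\[
f_0(y)=y_0,\qquad f_j(y)=y_0^2+\dots+y_j^2\quad (j=1,2,3).
\]
Let $\F_j$ be the partition of $\Ca$ into $\{p\}$ and the non-empty sets
\[
\{\exp_p(r\xi)\,:\,\xi\in S^{15},\ f_j(h(\xi))=c\},\qquad 0<r\le\pi/2,\ c\in\R .
\]

\begin{theorem}\label{thm-cayley}
Up to congruence, and apart from the foliation by points and the foliation with one leaf, the Cayley plane has exactly eight polar foliations:
\begin{enumerate}[(a)]
\item in codimension one, the orbit foliations of $\Spin(9)$ and of $\mathrm{Sp}(3)\cdot\mathrm{Sp}(1)$, that is, the tubes around a point and around $\mathbb HP^2$;
\item in codimension two and with a point leaf, the foliations $\F_0,\F_1,\F_2,\F_3$;
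\item in codimension two and without a point leaf, the orbit foliations of $\mathrm{SO}(3)\cdot\mathrm G_2$ and of $\mathrm{SU}(3)\cdot\mathrm{SU}(3)$.
\end{enumerate}
The only inhomogeneous one is $\F_3$.
\end{theorem}

The seven homogeneous foliations are known from the classification of polar actions \cite{Iw,PT,GK}. The foliation $\F_3$ is a direct transplant of an example of Ozeki and Takeuchi \cite{OT,FKM}. What is new is that there are no others.

\begin{remark}
In the cases of Corollary \ref{cor}(b), and on $\Ca$ for $\F\ne\F_3$, the basic functions are exactly the invariant functions of a compact group $G$. Hence symmetric criticality holds there for every $G$-invariant $C^1$ functional on $W^{1,p}(M)$, by \cite{Pa}.
\end{remark}

\begin{remark}
The fields $J_v$ used below, and Wilking's decomposition of Jacobi fields, are standard tools in this subject, cf.\ \cite{Ly14,LR}. The new point is that they force two conditions on the Jacobi operator of a horizontal vector, and that these conditions are incompatible in higher rank. The operator $\hS$ of Section \ref{sec-cayley} imitates the shape operator of a Hopf lift, as used in \cite{DV,DG}. Topological restrictions on the multiplicities of hypersurfaces in symmetric spaces go back to Tang \cite{Ta}; we prove the ones that we need.
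\end{remark}

\subsection*{This paper is organized as follows:}
In Section \ref{sec-review} we review the facts on polar foliations that we use. In Section \ref{sec-rank} we prove Theorem \ref{thm-rank} and Corollary \ref{cor}. In Section \ref{sec-cayley} we prove Theorem \ref{thm-cayley}, and we end with the part of Question \ref{question} that remains open.

\section{Review: a few facts about polar foliations}\label{sec-review}

Throughout this section, $\F$ is a polar foliation on a simply connected symmetric space $M$ of non-negative curvature. We fix a regular leaf $L$ and a point $p\in L$. We denote by $\varphi\colon(\tS,o)\to(M,p)$ the universal covering of the section through $p$. Thus $\tS$ is a simply connected symmetric space of non-negative curvature.

\subsection{Sections and walls}

The next theorem collects results from \cite{Al,AT,Ly10}; see also \cite[Chapter 5]{AB} and \cite{Ly14}.

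\begin{theorem}\label{thm-facts}\quad
\begin{enumerate}[(a)]
\item The leaves are closed, and the normal bundle of $L$ is globally flat. For $x\in L$, the parallel transport $\tau_x\colon\nu_pL\to\nu_xL$ is the differential of a local isometry between the sections through $p$ and $x$.
\item For each $\xi\in\nu_pL$, the map $x\mapsto\exp_x(\tau_x\xi)$ is a submersion of $L$ onto a leaf.
\item The points of $\tS$ that lie over singular leaves form a locally finite union of complete totally geodesic hypersurfaces, called \emph{walls}. The reflections in the walls generate a discrete group $W$ of isometries. Two points of $\tS$ lie over the same leaf if and only if they are in the same $W$-orbit.
\item Each vector normal to a leaf is tangent to a section. The infinitesimal foliation at a point $q$ is polar, and its sections are the tangent spaces at $q$ of the sections of $\F$.
\end{enumerate}
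\end{theorem}

The local isometries in (a) extend to Riemannian coverings defined on $\tS$. We obtain a smooth map
\[
\Phi\colon L\times\tS\to M,\qquad \Phi(x,\exp_o\xi)=\exp_x(\tau_x\xi).
\]
Each map $\Phi(x,\cdot)$ covers the section through $x$, and each set $\Phi(L\times\{s\})$ is a leaf. In particular, $\F$ is determined by the single leaf $L$.

\subsection{Vertical Jacobi fields}

For $v\in T_pL$ define a vector field along $\varphi$ by $J_v(s)=\mathrm d\Phi_{(p,s)}(v,0)$, and set
\[
E(s)=\{v\in T_pL\,:\,J_v(s)=0\}.
\]
By Theorem \ref{thm-facts}(b), the vectors $J_v(s)$ span the tangent space of the leaf $L_{\varphi(s)}$. Hence they are orthogonal to the section, and
\[
\dim E(s)=\dim L-\dim L_{\varphi(s)} .
\]

Recall that a \emph{$\Lambda$-Jacobi field} along a geodesic $\gamma$ is the variation field of a family of geodesics that leave the submanifold $\Lambda$ orthogonally. We only consider those that are orthogonal to $\gamma$. They form a space of dimension $\dim M-1$, and the times at which a non-zero member vanishes form a discrete set.

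\begin{lemma}\label{lem-jacobi}
Let $c$ be a geodesic of $\tS$, let $\gamma=\varphi\circ c$, and let $\Lambda$ be the leaf through $\gamma(0)$. Then each $J_v\circ c$ is a $\Lambda$-Jacobi field. If $\gamma$ contains a regular point, the space of $\Lambda$-Jacobi fields is the direct sum of $\{J_v\circ c\}$ and the space of Jacobi fields that are tangent to the section, orthogonal to $\gamma$, and zero at $t=0$.
\end{lemma}

\begin{proof}
The geodesics $t\mapsto\Phi(x,c(t))$ leave $\Lambda$ orthogonally, and so do the geodesics of the section that start at $\gamma(0)$. If $\gamma$ contains a regular point, the map $v\mapsto J_v\circ c$ is injective, and the two dimensions add up to $\dim M-1$.
\end{proof}

\begin{lemma}\label{lem-wall}
Let $H\subset\tS$ be a connected, complete, totally geodesic submanifold, and set $E_H=\{v: J_v|_H=0\}$. Then $E(s)=E_H$ for almost every $s\in H$.
\end{lemma}

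\begin{proof}
Choose $s_0\in H$ at which $\dim E(s)$ is minimal. Let $c$ be a geodesic of $H$ starting at $s_0$, and set $K=\{v: J_v\circ c=0\}\subset E(s_0)$. By Lemma \ref{lem-jacobi}, $E(c(t))=K$ for all $t$ outside a discrete set. Minimality then gives $K=E(s_0)$. Since $c$ is arbitrary, $E(s_0)=E_H$. The closed set $\{s\in H: E(s)\neq E_H\}$ meets each geodesic from $s_0$ at a discrete set of times, so it has measure zero.
\end{proof}

If $H$ is a wall, we call $m_H=\dim E_H$ its \emph{multiplicity}. It is positive, and it is the same for walls in the same $W$-orbit.

\begin{theorem}[Wilking {\cite[Corollary 10]{Wi}}]\label{thm-wilking}
Let $\gamma\colon\R\to M$ be a geodesic orthogonal to a submanifold $\Lambda$, in a manifold of non-negative curvature. The space of $\Lambda$-Jacobi fields is the direct sum of the span of those that vanish at some time and the space of those that are parallel.
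\end{theorem}

\section{Rank rigidity}\label{sec-rank}

We keep the notation of Section \ref{sec-review}. Let $\mf g=\mf k\oplus\mf p$ be the Lie algebra of transvections of $M$, with $\mf p=T_pM$, and let $\sigma$ be the corresponding involution. We extend the metric of $\mf p$ to an $\ad$-invariant inner product on $\mf g$ for which $\mf k\perp\mf p$. The Jacobi operator of $X\in\mf p$ is $R_X=-\ad_X^2|_{\mf p}$, so its kernel is the centralizer of $X$ in $\mf p$.

\subsection{The curved factors of a section}

\begin{proposition}\label{prop-main}
Suppose that $\tS=\Sigma_1\times\Sigma'$, where $\Sigma_1$ is a non-flat irreducible de Rham factor. Let $\nu_pL=\mf s_1\oplus\mf s'$ be the corresponding splitting. Then $M$ has an irreducible de Rham factor $M_1$ with $\mf s_1\subset T_pM_1$ and $\mf s'\perp T_pM_1$, and one of the following holds:
\begin{enumerate}[(a)]
\item $\mf s_1=T_pM_1$;
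\item $M_1$ has rank one and $\Sigma_1$ is a round sphere. If $\kappa$ is its curvature, then for some unit vector $X\in\mf s_1$ all eigenvalues of $R_X$ are of the form $\kappa k^2$ with $k\in\Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
We regard $\Sigma_1$ as a compact totally geodesic submanifold of $\tS$ through $o$. For a unit vector $X\in\mf s_1$, let $c_X$ be the geodesic of $\Sigma_1$ with $c_X'(0)=X$. The operator $R_X$ preserves $\nu_pL$ and $T_pL$, and it vanishes on $\mf s'$. Set
\[
\E_X=\sum_{t\in\R}E(c_X(t)).
\]

\smallskip\noindent\textbf{Step 1:} \emph{$\ker R_X\cap T_pL$ is the orthogonal complement of $\E_X$ in $T_pL$.}

Let $w\in\ker R_X$, and extend it to a parallel field $w(t)$ along $\varphi\circ c_X$. By the Jacobi equation, the function $t\mapsto\langle J_v(c_X(t)),w(t)\rangle$ is affine. It is also bounded, because $J_v$ is defined on the compact manifold $\Sigma_1$. Hence it is constant. If $J_v\circ c_X$ has a zero, it follows that $\langle v,w\rangle=0$. This shows that $\ker R_X\perp\E_X$.

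The two summands in Lemma \ref{lem-jacobi} are pointwise orthogonal, one being normal and the other tangent to the section. So Theorem \ref{thm-wilking} shows that $T_pL$ is the sum of $\E_X$ and the space of those $v$ for which $J_v\circ c_X$ is parallel. The latter space lies in $\ker R_X$, and Step 1 follows.

\smallskip\noindent\textbf{Step 2:} \emph{If $\Sigma_1$ meets no wall, then (a) holds.}

In this case $\E_X=0$ for every $X$. By Step 1, $\mf s_1$ commutes with $T_pL\oplus\mf s'$, which is its orthogonal complement in $\mf p$. Hence $\mf s_1+[\mf s_1,\mf s_1]$ is a $\sigma$-invariant ideal of $\mf g$, and $\mf s_1$ is the tangent space of a de Rham factor.

\smallskip
From now on, assume that $\Sigma_1$ meets a wall. No wall contains $o$, so the walls are transverse to $\Sigma_1$ and cut out totally geodesic hypersurfaces in it. An irreducible symmetric space with a totally geodesic hypersurface has constant curvature \cite{CN}. After scaling, $\Sigma_1$ is therefore a unit sphere of dimension at least two. Its singular points form a finite union of great hyperspheres $H_1,\dots,H_r$, each of which is connected.

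\smallskip\noindent\textbf{Step 3:} \emph{There are a unit vector $X\in\mf s_1$ and a subspace $\mf z\subset\mf p$ with $\mf s'\subset\mf z$ such that}
\begin{equation}\label{eq-centralizer}
\ker R_X=\R X\oplus\mf z,\qquad[\mf z,\mf s_1]=0 ,
\end{equation}
\emph{and such that all eigenvalues of $\ad_X$ on $\mf g$ lie in $i\Z$.}

Each great circle $c_X$ meets each $H_j$, in two antipodal points. By Lemma \ref{lem-wall}, for almost every $X$ we have $\E_X=\E$, where
\[
\E=E_{H_1}+\dots+E_{H_r}
\]
does not depend on $X$. Set $\mf z=(T_pL\cap\E^\perp)\oplus\mf s'$. By Step 1, $\ker R_X=\R X\oplus\mf z$ for almost every unit vector $X\in\mf s_1$. Such vectors span $\mf s_1$, so $[\mf z,\mf s_1]=0$. We fix one of them.

Let $\lambda^2>0$ be an eigenvalue of $R_X$ on $T_pL$, with eigenspace $V_\lambda$. By Step 1, $V_\lambda\subset\E$. So there are $j$ and $v\in E_{H_j}$ such that $v$ has a non-zero component in $V_\lambda$. The field $J_v\circ c_X$ vanishes at two times $t_0$ and $t_0+\pi$. In a parallel frame, its $V_\lambda$-component is $u\sin\lambda(t-t_0)$ with $u\neq0$. Hence $\lambda\in\Z$.

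On $\nu_pL$ the eigenvalues of $R_X$ are $0$ and $1$. Finally, $\ad_X$ interchanges $\mf k$ and $\mf p$, so $\ad_X^2$ has the same non-zero eigenvalues on both. This proves Step 3.

\smallskip\noindent\textbf{Step 4:} \emph{$\mf z$ commutes with a $\sigma$-invariant semisimple ideal of $\mf g$ that contains $X$.}

Choose a unit vector $Y\in\mf s_1$ orthogonal to $X$. Then $X$, $Y$, $[X,Y]$ span a $\sigma$-invariant subalgebra $\mf h\cong\mf{so}(3)$, and $[X,[X,Y]]=-Y$. Let $\mf c$ be the centralizer of $\mf h$ in $\mf g$, and set
\[
\mf m=\mf c^\perp=[\mf h,\mf g],\qquad\mf m_0=\mf m\cap\ker\ad_X .
\]
These subspaces are $\sigma$-invariant. By \eqref{eq-centralizer} we have $\mf z\subset\mf c$, and hence
\begin{equation}\label{eq-m0}
\mf m_0=(\mf m_0\cap\mf k)\oplus\R X .
\end{equation}
By Step 3, every irreducible $\mf h$-submodule of $\mf g$ has integer weights, so it contains a non-zero vector annihilated by $X$. Therefore $\mf m_0$ generates $\mf m$ as an $\mf h$-module.

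Now let $z\in\mf z$. The operator $\ad_z$ commutes with $\mf h$, so it preserves $\mf m_0$. It annihilates $X$. If $T\in\mf m_0\cap\mf k$, then $[z,T]\in\mf m_0\cap\mf p=\R X$ by \eqref{eq-m0}, while
\[
\langle[z,T],X\rangle=-\langle T,[z,X]\rangle=0 .
\]
Thus $\ad_z$ vanishes on $\mf m_0$, and hence on $\mf m$.

Let $\mf i$ be the subalgebra generated by $\mf m$. It is $\sigma$-invariant, contains $X$, and commutes with $\mf z$. Since $[\mf c,\mf m]\subset\mf m$ and $\mf g=\mf c\oplus\mf m$, it is an ideal. It lies in $[\mf g,\mf g]$, so it is semisimple.

\smallskip\noindent\textbf{Last step.}
The ideal $\mf i$ defines a direct factor $M_1$ of $M$ with $T_pM_1=\mf i\cap\mf p$. The centralizer of $\mf i$ is $\mf i^\perp$, so $\mf z\perp T_pM_1$. In particular $\mf s'\perp T_pM_1$. Each $Y'\in\mf s_1$ orthogonal to $X$ equals $-[X,[X,Y']]$, so $\mf s_1\subset T_pM_1$. By \eqref{eq-centralizer}, the centralizer of $X$ in $T_pM_1$ is $\R X$. Hence $M_1$ has rank one, and (b) holds.
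\end{proof}

\subsection{Proof of Theorem \ref{thm-rank}}
Lifting $\F$ to the universal cover, we may assume that $M$ is simply connected. If the sections are not flat, Proposition \ref{prop-main} applies, and $M_1=M$ because $M$ is irreducible. Case (b) is excluded by the assumption on the rank. In case (a) the regular leaves are points, so $\F$ is the foliation by points.\qed

\subsection{Proof of Corollary \ref{cor}}
By the splitting theorem of \cite{Ly14}, $(M,\F)$ is a direct product of three kinds of factors: the fibers of a projection onto a direct factor, a hyperpolar foliation, and polar foliations whose sections have constant positive curvature. A foliation with one leaf is hyperpolar. So for (a) it suffices to consider a foliation of the last kind.

By Proposition \ref{prop-main}, each normal space $\nu_xL$ is then tangent to an irreducible factor $M_1$. This factor does not depend on $x$, since $L$ is connected. Write $M=M_1\times M'$. Then $M'$ is tangent to $L$, so $L=L_1\times M'$. The map $\Phi$ shows that $\F$ is the product of a polar foliation of $M_1$ with the single leaf $M'$. Either $M_1$ is foliated by points or it has rank one. This proves (a).

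In (b), $\F$ is hyperpolar by Theorem \ref{thm-rank}, so its regular leaves are equifocal. Christ's theorem \cite{Ch} (see also \cite{GoH}) states that an irreducible equifocal submanifold of codimension at least two, in a simply connected compact symmetric space, is an orbit of a hyperpolar action. By \cite{Ko02}, a hyperpolar action of cohomogeneity at least two on an irreducible compact symmetric space has the same orbits as a Hermann action.\qed

\section{Polar foliations of the Cayley plane}\label{sec-cayley}

\subsection{A substitute for the Hopf lift}

All geodesics of $\Ca$ are closed, of length $\pi$. Each unit tangent vector $\xi$ lies in a unique octonionic line $\ell(\xi)$, which is an $8$-dimensional subspace. Distinct lines intersect trivially. The operator $R_\xi$ has the eigenvalue $4$ on $\ell(\xi)\cap\xi^\perp$ and the eigenvalue $1$ on $\ell(\xi)^\perp$.

Each tangent space carries anticommuting symmetric involutions $P_0,\dots,P_8$. Write $P(y)=\sum y_iP_i$, so that $P(y)^2=|y|^2$ and $\tr P(y)=0$. The Hopf map is $h(\xi)=(\langle P_i\xi,\xi\rangle)_i$, and the orthogonal projection onto $\ell(\xi)$ is $\Pi_\xi=\frac12\big(1+P(h(\xi))\big)$. Hence, for unit vectors $\xi$ and $v$,
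\begin{equation}\label{eq-proj}
|\Pi_\xi v|^2=\tfrac12\big(1+\langle h(\xi),h(v)\rangle\big).
\end{equation}

We also use Wolf's classification \cite{Wo}. Up to congruence, the proper complete totally geodesic submanifolds of positive dimension are $\R P^2$, $\mathbb CP^2$, $\mathbb HP^2$ and the spheres $S^k\subset\mathbb OP^1$. The tangent spaces of these spheres are contained in lines.

Let $\Lambda\subset\Ca$ be a submanifold, and let $\xi$ be a unit normal vector at a point $q$. Set $T=T_q\Lambda$ and $\mathcal W=\ell(\xi)\cap\xi^\perp$. Let $S_\xi$ be the shape operator, and let $B_\xi\colon\mathcal W\to T$ be the orthogonal projection. We define a symmetric operator on the abstract direct sum $T\oplus\mathcal W$ by
\[
\hS_\xi=\begin{pmatrix}S_\xi&B_\xi\\ B_\xi^*&0\end{pmatrix}.
\]

\begin{lemma}\label{lem-lift}
For $0<t<\pi$, the multiplicity of $\exp_q(t\xi)$ as a focal point of $\Lambda$ equals the multiplicity of $\cot t$ as an eigenvalue of $\hS_\xi$. In particular, the focal multiplicities in $(0,\pi)$ add up to $\dim\Lambda+7$.
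\end{lemma}

\begin{proof}
A $\Lambda$-Jacobi field has initial values $J(0)=v\in T$ and $J'(0)=-S_\xi v+n$, where $n$ is normal to $\Lambda$ and to $\xi$. In a parallel frame,
\[
J(t)=(1-\Pi_\xi)\big(\cos t\;v+\sin t\;J'(0)\big)+\Pi_\xi\big(\cos2t\;v+\sin t\cos t\;J'(0)\big).
\]
Let $\mu=\cot t$. If $\mu\ne0$, then $J(t)=0$ if and only if $J'(0)=-\mu v+\mu^{-1}\Pi_\xi v$. The normal part of this equation determines $n$. Its tangential part says that $(v,w)$, with $w=\mu^{-1}B_\xi^*v$, satisfies $\hS_\xi(v,w)=\mu(v,w)$.

If $\mu=0$, then $J(t)=0$ if and only if $B_\xi^*v=0$ and $w=J'(0)$ lies in $\mathcal W$. Such fields correspond to the pairs $(v,w)\in\ker\hS_\xi$.
\end{proof}

Now let $\F$ be a polar foliation of $\Ca$ that is neither the foliation by points nor a single leaf.

\begin{lemma}\label{lem-sections}
Either $\F$ has codimension one, or its sections are real projective planes of curvature $1$.
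\end{lemma}

\begin{proof}
A section of dimension at least two has positive curvature, so Proposition \ref{prop-main}(b) applies. The eigenvalues $1$ and $4$ are both of the form $\kappa k^2$, and $\kappa\geq1$. Hence $\kappa=1$, and Wolf's list leaves only $\R P^2$.
\end{proof}

Thus $\tS$ is $\R$ or the unit sphere $S^2$, and its geodesics have no conjugate points in $(0,\pi)$. Let $c$ be a unit speed geodesic of $\tS$ that is not contained in a wall. Let $\Lambda$ be the leaf over $c(0)$, and let $\xi$ be the initial velocity of $\Phi(x,c(t))$, for some $x\in L$. Lemmas \ref{lem-jacobi} and \ref{lem-lift} give:
\begin{equation}\label{eq-spectrum}
\text{for $0<t<\pi$, the multiplicity of $\cot t$ as an eigenvalue of $\hS_\xi$ is }\dim E(c(t)).
\end{equation}
For almost every direction of $c$, this dimension is $m_H$ when $c(t)$ lies on a wall $H$, by Lemma \ref{lem-wall}. The spectrum for the other directions follows by continuity. By Theorem \ref{thm-facts}(c) and (d), this describes $\hS_\xi$ for every unit normal vector of $\Lambda$.

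\subsection{Codimension two}

Here $W\subset\mathrm O(3)$ is a finite reflection group, and the walls are great circles. A geodesic that starts at a regular point crosses each wall once in $(0,\pi)$. Since $\dim L=14$, Lemma \ref{lem-lift} gives
\begin{equation}\label{eq-21}
\sum_Hm_H=21 .
\end{equation}

The walls cannot all pass through one point. Otherwise a generic geodesic from that point would meet no wall in $(0,\pi)$, contradicting Lemma \ref{lem-lift}. The types $A_3$ and $H_3$ have $6$ and $15$ walls, all conjugate, so \eqref{eq-21} excludes them. Hence $W$ has type $A_1\times I_2(g)$ or $B_3$.

\begin{lemma}
If $W$ has type $A_1\times I_2(g)$, then $\F$ is congruent to one of $\F_0,\dots,\F_3$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the leaf over the pole of the wall of the factor $A_1$. A generic geodesic from the pole meets a wall in $(0,\pi)$ only at $t=\pi/2$. So $\hS_\xi=0$ for all normal vectors $\xi$, by \eqref{eq-spectrum}. In particular $B_\xi=0$, which means that each normal space of $\Lambda$ is a union of lines. A normal space contains the tangent plane of a section, and this plane is not contained in a line. Hence the normal space is the whole tangent space, and $\Lambda$ is a point $p$.

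The foliation $\F$ is the image under $\exp_p$ of its infinitesimal foliation, which is the cone over an isoparametric family of hypersurfaces of $S^{15}$. If $\xi,\eta$ is an orthonormal basis of a section, then $\eta\perp\ell(\xi)$, because the section has curvature $1$. So the Hopf fibers are tangent to the hypersurfaces. The Hopf map is, up to scale, a Riemannian submersion with totally geodesic fibers. Therefore the family descends to an isoparametric family in $S^8$.

By M\"unzner \cite{Mu}, the number $g'$ of its principal curvatures is $1,2,3,4$ or $6$. Their multiplicities satisfy $7=g'(m_1+m_2)/2$, with $m_1=m_2$ if $g'$ is odd. Hence $g'\le2$, and the family consists of the level sets of one of $f_0,\dots,f_3$, up to a rotation. Rotations of $S^8$ lift to the isotropy group $\Spin(9)$.
\end{proof}

\begin{lemma}
If $W$ has type $B_3$, then $\F$ is congruent to the orbit foliation of $\mathrm{SO}(3)\cdot\mathrm G_2$ or of $\mathrm{SU}(3)\cdot\mathrm{SU}(3)$.
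\end{lemma}

\begin{proof}
Let the walls be $\{x_i=0\}$, with multiplicity $a$, and $\{x_i=\pm x_j\}$, with multiplicity $b$. By \eqref{eq-21}, $a+2b=7$. Let $\Lambda$ be the leaf over $(1,0,0)$. If the unit normal vector $\xi$ corresponds to $(0,\xi_2,\xi_3)$, then by \eqref{eq-spectrum} the spectrum of $\hS_\xi$ consists of
\begin{equation}\label{eq-B3}
0\ \ (a\text{ times}),\qquad \xi_2,\ -\xi_2,\ \xi_3,\ -\xi_3\ \ (b\text{ times each}).
\end{equation}
Therefore $d=\dim\Lambda=a+4b-7=2b\le6$, and $\tr\hS_\xi^2=2b=d$.

Let $v_1,\dots,v_d$ be an orthonormal basis of $T_q\Lambda$, and set $y=\sum h(v_i)$. By \eqref{eq-proj},
\[
2\tr B_\xi B_\xi^*=d+\langle P(y)\xi,\xi\rangle .
\]
Since $\tr\hS_\xi^2=\tr S_\xi^2+2\tr B_\xi B_\xi^*$, we get
\[
\tr S_\xi^2=-\langle P(y)\xi,\xi\rangle\qquad\text{for all unit }\xi\in\nu_q\Lambda .
\]
If $y\ne0$, the positive eigenspace of $P(y)$ has dimension $8$. It then meets $\nu_q\Lambda$, whose dimension is at least $10$, and this is a contradiction. So $y=0$ and $\Lambda$ is totally geodesic. As $y=0$, the space $T_q\Lambda$ is not contained in a line. Hence $\Lambda$ is $\R P^2$ or $\mathbb CP^2$.

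Every point of $\Ca$ has the form $\exp(t\xi)$ with $\xi$ a unit normal vector of $\Lambda$. Its leaf depends only on $t$ and on the unordered pair $\{|\xi_2|,|\xi_3|\}$. By \eqref{eq-B3}, this pair is determined by the spectrum of $\hS_\xi$. So every isometry that preserves $\Lambda$ preserves each leaf of $\F$.

The group $\mathrm{SO}(3)\cdot\mathrm G_2$ preserves $\R P^2$, and the group $\mathrm{SU}(3)\cdot\mathrm{SU}(3)$ preserves $\mathbb CP^2$. Both act polarly with cohomogeneity two \cite{GK,PT}. Hence $\F$ shares a regular leaf with the corresponding orbit foliation, and the two foliations coincide.
\end{proof}

\subsection{Codimension one}

Here there are two singular leaves $\Lambda_1,\Lambda_2$, of codimensions $m_1+1$ and $m_2+1$, where we take $m_1\ge m_2\ge1$. A horizontal geodesic meets them alternately, at equal intervals. Say that it meets each of them $k$ times in a period $\pi$. Lemma \ref{lem-lift}, applied to $L$, gives
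\[
k(m_1+m_2)=22 ,
\]
so $k\in\{1,2,11\}$.

If $k=1$, then \eqref{eq-spectrum} gives $\hS_\xi=0$ along $\Lambda_1$. So $\Lambda_1$ is totally geodesic, and its normal spaces are unions of lines. It is a point or $\mathbb OP^1$, and in both cases $\F$ is a foliation by concentric geodesic spheres.

\begin{lemma}
If $k\neq1$, then $k=2$ and $(m_1,m_2)=(7,4)$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the homotopy fiber of the inclusion $L\to\Ca$. We use the Serre spectral sequence of this fibration. Its non-zero columns have degrees $0$, $8$ and $16$.

Suppose that $k=11$, so that $m_1=m_2=1$. Then $\Ca$ is the double mapping cylinder of the two circle bundles $L\to\Lambda_i$. By Grove and Halperin \cite{GrH}, in this situation $\Omega$ has the rational homotopy type of
\[
S^1\times S^1\times\Omega S^3,\qquad S^1\times S^3\times\Omega S^5\qquad\text{or}\qquad S^3\times S^3\times\Omega S^7 .
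\]
So $H^*(\Omega;\mathbb Q)$ is infinite dimensional, and it is generated as an algebra in degrees at most $6$. All differentials vanish on these generators for degree reasons. Hence $H^*(L;\mathbb Q)$ is infinite dimensional, which is impossible.

Thus $k=2$ and $m_1+m_2=11$. Apply Morse theory to the energy on the space of paths from $L$ to a regular point. It shows that $\Omega$ is homotopy equivalent to a complex whose cells have dimension $0$, $m_2$, $m_1$ or at least $11$. If $m_1\ne7$, then $H^7(\Omega;\Z_2)=0$. The spectral sequence then gives $H^7(L;\Z_2)=0$ and $H^8(L;\Z_2)\neq0$. This contradicts Poincar\'e duality, since $\dim L=15$.
\end{proof}

\begin{lemma}
If $k=2$ and $(m_1,m_2)=(7,4)$, then $\Lambda_1$ is a totally geodesic $\mathbb HP^2$.
\end{lemma}

\begin{proof}
Fix $q\in\Lambda_1$. The tangent space $T$ and the normal space $\nu$ at $q$ both have dimension $8$. By \eqref{eq-spectrum}, for every unit vector $\xi\in\nu$ the operator $\hS_\xi$ has the eigenvalues $1,0,-1$, with multiplicities $4,7,4$. The right-hand blocks of the identity $\hS_\xi^3=\hS_\xi$ read
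\begin{equation}\label{eq-blocks}
(S_\xi^2+B_\xi B_\xi^*)B_\xi=B_\xi,\qquad B_\xi^*S_\xi B_\xi=0 .
\end{equation}

\smallskip\noindent\textbf{Step 1:} \emph{There is no $\alpha>0$ such that $S_\xi^2=\alpha\,\mathrm{Id}$ for all unit $\xi\in\nu$.}

Otherwise an orthonormal basis of $\nu$ would give eight anticommuting symmetric involutions of $T$. The first of them has two eigenspaces of dimension $4$. The other seven map a unit vector of one eigenspace to seven orthonormal vectors of the other, which is impossible.

In particular $\nu$ is not a line, since then $B_\xi=0$ and $S_\xi^2=\mathrm{Id}$ for all unit $\xi\in\nu$.

\smallskip\noindent\textbf{Step 2:} \emph{There is $\alpha\in[0,1)$, independent of $\xi$, such that $B_\xi$ has rank $4$ and $B_\xi B_\xi^*=1-\alpha$ on its image.}

The quadratic form of $\hS_\xi$ vanishes on $\mathcal W$, and it has signature $(4,4)$ modulo its kernel. The image of $\mathcal W$ modulo this kernel has dimension $\operatorname{rank}B_\xi$. Hence $\operatorname{rank}B_\xi\le4$, and $U(\xi)=\ell(\xi)\cap\nu$ has dimension at least $4$. Since $\nu$ is not a line and distinct lines intersect trivially, $\dim U(\xi)=4$ for all $\xi$.

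Consider the quadratic form $\eta\mapsto|\Pi_\xi\eta|^2$ on $\nu$. Its eigenspace for the eigenvalue $1$ is $U(\xi)$. Let $\alpha<1$ be its smallest eigenvalue, with unit eigenvector $\eta$. By \eqref{eq-proj}, the form is constant on the unit sphere of $U(\eta)$, so this whole subspace consists of minimizers. Thus $\nu=U(\xi)\oplus U(\eta)$ is the orthogonal decomposition into eigenspaces, and
\[
2\alpha=1+\langle h(\xi),h(\eta)\rangle .
\]
The vector $y=(\tr P_i|_\nu)_i\in\R^9$, formed from the traces of the restricted quadratic forms, depends only on $\nu$. It equals $4h(\xi)+4h(\eta)$. So $\alpha=|y|^2/64$ does not depend on $\xi$.

The squared cosines of the principal angles between $\ell(\xi)$ and $\nu$ are $1$ and $\alpha$, four times each. Hence the non-zero eigenvalues of $B_\xi^*B_\xi$ are $1-\alpha$, four times. This proves Step 2.

\smallskip\noindent\textbf{Step 3:} \emph{Conclusion.}

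Let $I\subset T$ be the image of $B_\xi$. By \eqref{eq-blocks} and Step 2, $S_\xi^2=\alpha$ on $I$ and $S_\xi I\perp I$. If $\alpha>0$, then $T=I\oplus S_\xi I$. So $S_\xi^2=\alpha\,\mathrm{Id}$ for all unit $\xi$, against Step 1. Hence $\alpha=0$, and
\[
\tr S_\xi^2=\tr\hS_\xi^2-2\tr B_\xi B_\xi^*=8-8=0 .
\]
Thus $\Lambda_1$ is totally geodesic, of dimension $8$. Its normal spaces are not lines, so it is $\mathbb HP^2$.
\end{proof}

The tubes around $\mathbb HP^2$ are the orbits of $\mathrm{Sp}(3)\cdot\mathrm{Sp}(1)$, see \cite{Iw}.

\subsection{Proof of Theorem \ref{thm-cayley}}
The previous subsections show that $\F$ is congruent to one of the eight listed partitions. These are distinguished by their codimension and by the dimensions of their singular leaves. Those in (a) and (c) are polar by \cite{Iw,PT,GK}. It remains to discuss $\F_j$.

The level sets of $f_j\circ h$ form an isoparametric family in $S^{15}$. For $j=0$ it is the family of products $S^7\times S^7$. For $j\geq 1$ it is the family of \cite{FKM} associated with $P_0,\dots,P_j$. Hence $\F_j$ is a singular foliation in the open ball of radius $\pi/2$ around $p$. Near the cut locus $S^8$, choose a local orthogonal trivialization of its normal bundle. There $\F_j$ is the product of the level sets of $f_j$ with concentric spheres, so it is a singular foliation there too.

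In polar coordinates around $p$, the metric is
\[
\mathrm dr^2+\sin^2r\,(g_{\mathrm{hor}}+\cos^2r\;g_{\mathrm{ver}}),
\]
where the splitting refers to the Hopf fibration. The leaves contain the Hopf fibers, so in the open ball they have the same normal spaces as for the flat metric. If $\xi,\eta$ is an orthonormal basis of a section of the Euclidean cone, then $\eta\perp\ell(\xi)$. So $\exp_p$ maps this section onto a totally geodesic $\R P^2$, which meets all leaves orthogonally.

In the open ball, every vector normal to a leaf is tangent to one of these planes. On the cut locus, such a vector is the sum of two parts. The part normal to $S^8$ is tangent to a geodesic $\exp_p(t\xi)$. The part tangent to $S^8$ is the image of a horizontal vector $\eta$ at $\xi$ that is normal to the level set of $f_j\circ h$. So the vector is again tangent to one of the planes. Therefore $\F_j$ is a polar foliation.

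The leaves of $\F_0$, $\F_1$, $\F_2$ are preserved by $\Spin(8)$, $\Spin(2)\cdot\Spin(7)$, $\Spin(3)\cdot\Spin(6)$, respectively. These groups act polarly with cohomogeneity two \cite{PT}, so the three foliations are homogeneous. The infinitesimal foliation of $\F_3$ at $p$ is the family with multiplicities $(3,4)$ in $S^{15}$, which is inhomogeneous \cite{OT,FKM}. Hence $\F_3$ is inhomogeneous.\qed

\subsection{An open problem}
In codimension one every SRF is hyperpolar, so Theorem \ref{thm-rank} gives no information there. For irreducible spaces of higher rank, this is the only part of Question \ref{question} that we leave open.

\begin{question}
What are the SRFs of codimension one on irreducible compact symmetric spaces of rank at least two?
\end{question}

\begin{thebibliography}{99}
\bibitem{Al} M. M. Alexandrino, \emph{Singular Riemannian foliations with sections}, Illinois J. Math. 48 (2004).
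\bibitem{AB} M. M. Alexandrino, R. G. Bettiol, \emph{Lie Groups and Geometric Aspects of Isometric Actions}, Springer, 2015.
\bibitem{ACCI} M. M. Alexandrino, L. F. Cavenaghi, D. Corro, M. K. Inagaki, \emph{Singular Riemannian foliations, variational problems and principles of symmetric criticalities}, arXiv preprint (2023).
\bibitem{AT} M. M. Alexandrino, D. T\"oben, \emph{Singular Riemannian foliations on simply connected spaces}, Differential Geom. Appl. 24 (2006).
\bibitem{Bi} L. Biliotti, \emph{Coisotropic and polar actions on compact irreducible Hermitian symmetric spaces}, Trans. Amer. Math. Soc. 358 (2006).
\bibitem{CN} B.-Y. Chen, T. Nagano, \emph{Totally geodesic submanifolds of symmetric spaces II}, Duke Math. J. 45 (1978).
\bibitem{Ch} U. Christ, \emph{Homogeneity of equifocal submanifolds}, J. Differential Geom. 62 (2002).
\bibitem{DV} M. Dom\'inguez-V\'azquez, \emph{Isoparametric foliations on complex projective spaces}, Trans. Amer. Math. Soc. 368 (2016).
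\bibitem{DG} M. Dom\'inguez-V\'azquez, C. Gorodski, \emph{Polar foliations on quaternionic projective spaces}, Tohoku Math. J. 70 (2018).
\bibitem{FKM} D. Ferus, H. Karcher, H. F. M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. 177 (1981).
\bibitem{GoH} C. Gorodski, E. Heintze, \emph{Homogeneous structures and rigidity of isoparametric submanifolds in Hilbert space}, J. Fixed Point Theory Appl. 11 (2012).
\bibitem{GK} C. Gorodski, A. Kollross, \emph{Some remarks on polar actions}, Ann. Global Anal. Geom. 49 (2016).
\bibitem{GrH} K. Grove, S. Halperin, \emph{Dupin hypersurfaces, group actions and the double mapping cylinder}, J. Differential Geom. 26 (1987).
\bibitem{Iw} K. Iwata, \emph{Compact transformation groups on rational cohomology Cayley projective planes}, T\^ohoku Math. J. 33 (1981).
\bibitem{Ko02} A. Kollross, \emph{A classification of hyperpolar and cohomogeneity one actions}, Trans. Amer. Math. Soc. 354 (2002).
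\bibitem{Ko07} A. Kollross, \emph{Polar actions on symmetric spaces}, J. Differential Geom. 77 (2007).
\bibitem{KL} A. Kollross, A. Lytchak, \emph{Polar actions on symmetric spaces of higher rank}, Bull. Lond. Math. Soc. 45 (2013).
\bibitem{KrL} L. Kramer, A. Lytchak, \emph{Homogeneous compact geometries}, Transform. Groups 19 (2014).
\bibitem{LR} X. Liu, M. Radeschi, \emph{Polar foliations on symmetric spaces and mean curvature flow}, J. Reine Angew. Math. 791 (2022).
\bibitem{Ly10} A. Lytchak, \emph{Geometric resolution of singular Riemannian foliations}, Geom. Dedicata 149 (2010).
\bibitem{Ly14} A. Lytchak, \emph{Polar foliations of symmetric spaces}, Geom. Funct. Anal. 24 (2014).
\bibitem{Mu} H. F. M\"unzner, \emph{Isoparametrische Hyperfl\"achen in Sph\"aren I, II}, Math. Ann. 251 (1980) and 256 (1981).
\bibitem{OT} H. Ozeki, M. Takeuchi, \emph{On some types of isoparametric hypersurfaces in spheres I}, T\^ohoku Math. J. 27 (1975).
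\bibitem{Pa} R. S. Palais, \emph{The principle of symmetric criticality}, Comm. Math. Phys. 69 (1979).
\bibitem{PT} F. Podest\`a, G. Thorbergsson, \emph{Polar actions on rank-one symmetric spaces}, J. Differential Geom. 53 (1999).
\bibitem{Ta} Z. Tang, \emph{Multiplicities of equifocal hypersurfaces in symmetric spaces}, Asian J. Math. 2 (1998).
\bibitem{Th} G. Thorbergsson, \emph{Isoparametric foliations and their buildings}, Ann. of Math. 133 (1991).
\bibitem{Wi} B. Wilking, \emph{A duality theorem for Riemannian foliations in nonnegative sectional curvature}, Geom. Funct. Anal. 17 (2007).
\bibitem{Wo} J. A. Wolf, \emph{Elliptic spaces in Grassmann manifolds}, Illinois J. Math. 7 (1963).
\end{thebibliography}

\end{document}
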